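\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[all]{xy}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title[Dirichlet and Neumann eigenvalues]{Koszul complexes and inequalities between Dirichlet and Neumann eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dirichlet eigenvalues $\lambda_k$ and the Neumann eigenvalues $\mu_k$ of $(-\Delta)^m$ are compared on an arbitrary bounded Lipschitz domain in $\R^d$. Trial spaces are built from a Koszul complex, and the inequality $\mu_{k+N}\le\lambda_k$ is proved for all $k$, $m$ and $d$, where $N$ is the dimension of the Neumann kernel. The case $m=2$ settles Provenzano's conjecture on free and clamped plates. Larger shifts of the index are then derived from plane waves. For $d\ge5$ a shift growing like a power of $k$ is obtained, with a constant independent of the domain, and for $d\geq100$ a shift exponential in $d$ is obtained for every $k$. In particular, the Levine--Weinberger conjecture $\mu_{k+d}\le\lambda_k$ for the Laplacian is proved in all dimensions $d\ge100$.
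\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to bound the Neumann eigenvalues of the polyharmonic operator by Dirichlet eigenvalues of lower index, with no convexity, symmetry or topological condition on the domain.

Let $\Omega\subset\R^d$ be a bounded Lipschitz domain and let $m\ge1$. Denote by
\[
0<\lambda_1\le\lambda_2\le\cdots\qquad\text{and}\qquad 0=\mu_1\le\mu_2\le\cdots
\]
the eigenvalues in $L^2(\Omega)$ of the form $\int_\Omega|\nabla^mu|^2$ on $H_0^m(\Omega)$ and on $H^m(\Omega)$, respectively. For $m=2$ they describe the clamped and the free plate. We look for shifts $s$ such that
\begin{equation}\label{eq:shift}
\mu_{k+s}\le\lambda_k .
\end{equation}

For the Laplacian, Payne \cite{Payne} obtained $s=2$ on smooth convex planar domains. Levine and Weinberger \cite{LevineWeinberger} obtained $s=d$ on convex domains in $\R^d$ and asked whether convexity is needed. The assertion that $s=d$ works on every domain is known as the Levine--Weinberger conjecture; see also \cite{BLP}. On general domains $s=1$ was proved by Friedlander \cite{Friedlander} and, by a short argument, by Filonov \cite{Filonov}. Rohleder \cite{Rohleder} reached $s=2$ on simply connected planar domains. For $d\ge4$, shifts of order $k^{1-3/d}$ are available from Safarov and Filonov \cite{SafarovFilonov} and from Freitas and Gama \cite{FreitasGama}, with constants that depend on the domain. To our knowledge, there is no dimension in which a shift $s\geq2$ has been proved for all domains and all $k$.

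For general $m$ and $d\ge2$, Provenzano \cite{Provenzano} proved $\mu_{k+m}<\lambda_k$. For $m=2$ he conjectured that \eqref{eq:shift} holds with $s=d+1$, the dimension of the Neumann kernel. Lotoreichik \cite{Lotoreichik} obtained $s=d$ in this case, and $s=d+1$ under symmetry assumptions on $\Omega$.

Two questions thus present themselves. Can the index always be shifted by the full dimension of the Neumann kernel? Can it be shifted further, uniformly in the domain? The first question is answered completely in Theorem~\ref{th:kernel}: for all $k,m,d\ge1$,
\begin{equation}\label{eq:main1}
\mu_{k+N}\le\lambda_k,\qquad N=\binom{d+m-1}{d}.
\end{equation}
The theorem also covers anisotropic operators, and plates with any admissible Poisson ratio. The second question is answered in high dimensions in Theorem~\ref{th:high}. For every $m\ge 1$, every $\Omega$ and every $k$, inequality \eqref{eq:shift} holds with an integer $s$ satisfying
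\begin{equation}\label{eq:main2}
s\ge c(d)\,k^{1-\frac1d-\frac4{d+1}}\quad\text{if }d\ge5,\qquad\quad
s\ge\frac{(e/2)^d}{5d^5}>d\quad\text{if }d\ge100.
\end{equation}
Hence the Levine--Weinberger conjecture is true for $d\ge100$. For $5\le d\le99$ we prove it only for $k\ge k_0(d)$, with $k_0(d)$ independent of $\Omega$. We make no progress on it for $d\le4$.

Our argument has a parallel in the construction of $\div\div$-conforming finite elements by Chen and Huang \cite{ChenHuang}. They run a Koszul complex against the polynomial $\div\div$ complex,
\[
\xymatrix@C=3.2em{
\boldsymbol{RT}\ar@<0.4ex>[r]^-{\subset} & \mathbb P_{\ell+1}(\R^2)\ar@<0.4ex>[r]^-{\sym\curl}\ar@<0.4ex>[l] & \mathbb P_\ell(\mathbb S)\ar@<0.4ex>[r]^-{\div\div}\ar@<0.4ex>[l]^-{x^\perp} & \mathbb P_{\ell-2},\ar@<0.4ex>[l]^-{xx^{\intercal}} }
\]
where $\mathbb S$ denotes the symmetric matrices. Going one step back and one step forward is a bijection of $\mathbb P_{\ell-2}$, which gives an explicit right inverse of $\div\div$. Green's identity for stresses with vanishing traces splits off the linear polynomials, and a count of dimensions finishes the argument.

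Our proof of \eqref{eq:main1} has three similar steps, in the frequency variable $\xi$. For $m=2$, the maps $q\mapsto\xi\xi^{\intercal}q$ and $\tau\mapsto\xi^{\intercal}\tau\xi$, which also appear in \cite{ChenHuang}, are continued by exterior powers to two opposite complexes $\delta$ and $\kappa$. For general $m$ the same construction gives
\[
(\delta(\xi)+\kappa(\xi))^2=|\xi|^{2m}.
\]
The resulting right inverse sends Dirichlet eigenfunctions to Neumann trial functions without increasing the largest Rayleigh quotient. By Green's identity, all polynomials of degree less than $m$ can be added to these trial functions at no cost. The operator $\delta+\kappa$ is modeled on the classical Hodge--Dirac operator. The use of several copies of the Dirichlet eigenfunctions inside a complex appears, for the planar de Rham complex, in \cite{Rohleder}.

The proof of \eqref{eq:main2} keeps Green's identity and the dimension count, but takes its trial functions from plane waves, as in \cite{Friedlander,Filonov}. Counting them through an integral operator on the sphere is an idea of \cite{SafarovFilonov}. What is new is that the domain is eliminated from the estimate and the dependence on $d$ is controlled.

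Section 2 contains the notation, Green's identity and a counting lemma. In Section 3 we construct the Koszul complex and prove \eqref{eq:main1}. The bounds \eqref{eq:main2} are established in Section 4.

\section{The Dirichlet and Neumann problems}
This section introduces a class of eigenvalue problems containing the polyharmonic one, together with two elementary tools.

\subsection{Notation}
Functions are complex valued. The inner product and norm of $L^2(\Omega)$ are $(\cdot,\cdot)$ and $\|\cdot\|$, and a subscript indicates any other domain of integration. Functions in $L^2(\Omega)$ and $H_0^m(\Omega)$ are extended by zero when needed. We write $D=-i\nabla$, $\hat f(\xi)=\int f(x)e^{-i\xi\cdot x}\dd x$ and $t_+=\max\{t,0\}$. Let $\mathbb P_{m-1}$ be the space of polynomials of degree at most $m-1$, and $\mathbb H_m$ the space of homogeneous polynomials of degree $m$. Then $N=\dim\mathbb P_{m-1}$.

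Fix polynomials $p_1,\dots,p_J$ with real coefficients which span $\mathbb H_m$, and put
\[
a(u,v):=\sum_{j=1}^J(p_j(D)u,p_j(D)v),\qquad P(\xi):=\sum_{j=1}^Jp_j(\xi)^2 .
\]
The symbol $P(\xi)$ is comparable to $|\xi|^{2m}$, and $a(u,u)+\|u\|^2$ is equivalent to the squared norm of $H^m(\Omega)$. Let $\lambda_k$ and $\mu_k$ be the eigenvalues of $a$ on $H_0^m(\Omega)$ and $H^m(\Omega)$, repeated according to multiplicity. Let $\varphi_1,\varphi_2,\dots$ be corresponding orthonormal Dirichlet eigenfunctions, and set $E_k:=\operatorname{span}\{\varphi_1,\dots,\varphi_k\}$. Thus
\begin{equation}\label{eq:Ek}
a(\varphi,\varphi)\le\lambda_k\|\varphi\|^2\quad\forall~\varphi\in E_k .
\end{equation}

The \emph{polyharmonic case} is the choice $\{p_j\}=\{\sqrt{m!/\alpha!}\,\xi^\alpha:|\alpha|=m\}$, for which
\begin{equation}\label{eq:poly}
a(u,u)=\|\nabla^mu\|^2,\qquad \sum_jp_j(\xi)p_j(\eta)=(\xi\cdot\eta)^m,\qquad P(D)=(-\Delta)^m .
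\end{equation}
Every real positive definite quadratic form in the $m$th derivatives arises from some choice of the $p_j$. An example is the plate energy density $(1-\nu)|\nabla^2u|^2+\nu|\Delta u|^2$ with $-1/(d-1)<\nu<1$.

For a finite-dimensional Hermitian space $X$, the form $a$ is extended to $H^m(\Omega;X)$ by summing over the components in an orthonormal basis. Then \eqref{eq:Ek} holds on $E_k\otimes X$.

\subsection{Green's identity}
Only the case of vanishing traces is needed.

\begin{lemma}[Green's identity]\label{lm:green}
Let $\varphi\in H_0^m(\Omega)$. Then
\begin{align}
(p_j(D)\varphi,v)&=(\varphi,p_j(D)v)&&\forall~v\in H^m(\Omega),\ 1\le j\le J,\label{eq:green1}\\
a(\varphi,v)&=(\varphi,P(D)v)&&\forall~v\in H^{2m}(\Omega).\label{eq:green2}
\end{align}
\end{lemma}
\begin{proof}
Since $p_j$ is real, \eqref{eq:green1} holds for $\varphi\in C_0^\infty(\Omega)$, and it extends by density. Applying it with $p_j(D)v$ in place of $v$ and summing over $j$ gives \eqref{eq:green2}.
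\end{proof}

\subsection{Counting with vector-valued functions}
The min-max principle can be applied to several copies of the Neumann problem at once.

\begin{lemma}\label{lm:count}
Let $X\neq\{0\}$ be a finite-dimensional Hermitian space. Every subspace of $H^m(\Omega;X)$ of dimension $n\dim X$, $n\geq1$, contains a function $v\ne0$ with $a(v,v)\ge\mu_n\|v\|^2$.
\end{lemma}
\begin{proof}
Require each component of $v$ to be orthogonal to the first $n-1$ Neumann eigenfunctions. These are $(n-1)\dim X$ linear conditions, so the subspace contains a nonzero solution.
\end{proof}

\section{Koszul complex and the shift by the kernel}
In this section we write $P$ as the square of a matrix polynomial by means of two opposite complexes. We then invert the corresponding differential operator and use the inverse to build a Neumann trial space.

\subsection{Polynomial complexes}
Let $\Lambda=\Lambda^0\oplus\dots\oplus\Lambda^J$ be the exterior algebra of $\mathbb C^J$ with its standard inner product, and let $e_1,\dots,e_J$ be the standard basis of $\mathbb C^J$. Denote by $\varepsilon_j$ the exterior multiplication by $e_j$ and by $\iota_j$ its adjoint. These operators satisfy
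\begin{equation}\label{eq:car}
\varepsilon_j\varepsilon_l+\varepsilon_l\varepsilon_j=0,\qquad
\iota_j\iota_l+\iota_l\iota_j=0,\qquad
\varepsilon_j\iota_l+\iota_l\varepsilon_j=(e_j\cdot e_l)I .
\end{equation}
For $\xi\in\R^d$ define
\[
\delta(\xi):=\sum_jp_j(\xi)\varepsilon_j,\qquad\kappa(\xi):=\sum_jp_j(\xi)\iota_j,\qquad L(\xi):=\delta(\xi)+\kappa(\xi).
\]
The maps $\kappa$ form the Koszul complex of $p_1,\dots,p_J$, and the maps $\delta$ run in the opposite direction:
\[
\xymatrix@C=3em{
\Lambda^0\ar@<0.4ex>[r]^-{\delta} & \Lambda^1\ar@<0.4ex>[r]^-{\delta}\ar@<0.4ex>[l]^-{\kappa} & \cdots\ar@<0.4ex>[r]^-{\delta}\ar@<0.4ex>[l]^-{\kappa} & \Lambda^J.\ar@<0.4ex>[l]^-{\kappa} }
\]
In the biharmonic case $\Lambda^1$ is identified with the symmetric matrices, and the first pair of arrows is $q\mapsto\xi\xi^{\intercal}q$ and $\tau\mapsto\xi^{\intercal}\tau\xi$.

\begin{lemma}\label{lm:koszul}
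The matrix $L(\xi)$ is Hermitian and $L(\xi)^2=P(\xi)I$. Moreover, for $\varphi\in H_0^m(\Omega;\Lambda)$ and $v\in H^m(\Omega;\Lambda)$,
\begin{equation}\label{eq:L}
\|L(D)\varphi\|^2=a(\varphi,\varphi),\qquad (L(D)\varphi,v)=(\varphi,L(D)v).
\end{equation}
\end{lemma}
\begin{proof}
The $p_j$ are real, so $\kappa(\xi)=\delta(\xi)^*$. From \eqref{eq:car} we get $\delta^2=\kappa^2=0$ and $\delta\kappa+\kappa\delta=PI$, whence $L^2=PI$. It follows that $|L\hat\varphi|^2=P|\hat\varphi|^2$, and Plancherel's theorem gives the first identity in \eqref{eq:L}. The second follows from \eqref{eq:green1}, because each $\varepsilon_j+\iota_j$ is Hermitian.
\end{proof}

\subsection{A right inverse}
By Lemma~\ref{lm:koszul}, $L(\xi)$ is a bijection for $\xi\neq0$. Its inverse yields the following operator.

\begin{lemma}\label{lm:inverse}
There is a linear map $R:L^2(\Omega;\Lambda)\to H^m_{\rm loc}(\R^d;\Lambda)$ such that
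\begin{equation}\label{eq:Rhat}
\widehat{D^\alpha R\varphi}(\xi)=\xi^\alpha L(\xi)^{-1}\hat\varphi(\xi)\quad\text{for }|\alpha|=m .
\end{equation}
It satisfies
\begin{equation}\label{eq:R}
L(D)R\varphi=\varphi\ \text{ in }\R^d,\qquad \sum_j\|p_j(D)R\varphi\|_{\R^d}^2=\|\varphi\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
The norm of $L(\xi)^{-1}$ is $P(\xi)^{-1/2}\le C|\xi|^{-m}$, and $\hat\varphi$ is bounded and square integrable. Set $R\varphi:=u_1+u_2$, where $u_1\in H^m(\R^d;\Lambda)$ has Fourier transform $\mathbf 1_{\{|\xi|>1\}}L^{-1}\hat\varphi$ and
\[
u_2(x):=\frac1{(2\pi)^d}\int_{|\xi|<1}\Big(e^{i\xi\cdot x}-\sum_{l=0}^{m-1}\frac{(i\xi\cdot x)^l}{l!}\Big)L(\xi)^{-1}\hat\varphi(\xi)\dd\xi .
\]
The bracket and all its $x$-derivatives are $O(|\xi|^m)$, locally uniformly in $x$. Hence $u_2$ is smooth and may be differentiated under the integral sign. Derivatives of order $m$ annihilate the sum over $l$, which proves \eqref{eq:Rhat}. The first identity in \eqref{eq:R} is then immediate. The second follows from
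\[
\sum_j|p_jL^{-1}\hat\varphi|^2=P\,|L^{-1}\hat\varphi|^2=|\hat\varphi|^2 .\qedhere
\]
\end{proof}

\subsection{The eigenvalue inequality}
We can now prove \eqref{eq:main1} for every form $a$ of Section 2.

\begin{theorem}\label{th:kernel}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain and $N=\binom{d+m-1}{d}$. Then
\[
\mu_{k+N}\le\lambda_k\quad\forall~k\ge1 .
\]
The inequality is strict if the multiplicity of $\lambda_k$ is less than $\dim\mathbb H_m$.
\end{theorem}
\begin{proof}
\emph{Step 1. The trial space.} Let $U\subset H^m(\Omega;\Lambda)$ consist of the restrictions to $\Omega$ of the functions
\begin{equation}\label{eq:trial}
v=R\varphi+q,\qquad\varphi\in E_k\otimes\Lambda,\quad q\in\mathbb P_{m-1}\otimes\Lambda .
\end{equation}
Since $L(D)q=0$, we have $L(D)v=\varphi$. If $v=0$ in $\Omega$, then $\varphi=0$ and consequently $q=0$. Therefore $\dim U=(k+N)\dim\Lambda$.

\medskip
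\noindent\emph{Step 2. The Rayleigh quotient.} The polynomial $q$ carries no energy, and restriction from $\R^d$ to $\Omega$ does not increase the energy. So \eqref{eq:R} gives
\begin{equation}\label{eq:upper}
a(v,v)\le\|\varphi\|^2 .
\end{equation}
On the other hand, by \eqref{eq:L} and \eqref{eq:Ek},
\begin{equation}\label{eq:lower}
\|\varphi\|^2=(\varphi,L(D)v)=(L(D)\varphi,v)\le\|L(D)\varphi\|\,\|v\|\le\lambda_k^{1/2}\|\varphi\|\,\|v\| .
\end{equation}
Thus $a(v,v)\le\|\varphi\|^2\le\lambda_k\|v\|^2$ for all $v\in U$. Lemma~\ref{lm:count} with $n=k+N$ provides a nonzero $v\in U$ with $\mu_{k+N}\|v\|^2\le a(v,v)$, and the inequality follows.

\medskip
\noindent\emph{Step 3. The case of equality.} Suppose $\mu_{k+N}=\lambda_k$. Regard the function $v$ just found as defined on $\R^d$ by \eqref{eq:trial}. Then $\varphi\ne0$, and equality holds throughout \eqref{eq:upper} and \eqref{eq:lower}.

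Let $|\alpha|=m$. Equality in \eqref{eq:upper} shows that $D^\alpha v=0$ outside $\Omega$. Since $\varphi\in H^m(\R^d;\Lambda)$, formula \eqref{eq:Rhat} shows that $D^\alpha v\in H^m(\R^d;\Lambda)$. As $\Omega$ is Lipschitz, $D^\alpha v\in H_0^m(\Omega;\Lambda)$. Equality in \eqref{eq:lower} gives $L(D)\varphi=\lambda_kv$, that is, $P(D)v=\lambda_kv$ in $\Omega$.

Choose a component $w$ of $v$ and $|\alpha|=m$ with $D^\alpha w\ne0$. By the above, $p\mapsto p(D)w$ maps $\mathbb H_m$ into the Dirichlet eigenspace of $\lambda_k$. If $p(D)w=0$, then $p\,\widehat{D^\alpha w}=0$ on $\R^d$, and hence $p=0$. The eigenspace therefore has dimension at least $\dim\mathbb H_m$.
\end{proof}

For $m=2$ we obtain $\mu_{k+d+1}\le\lambda_k$, which is Provenzano's conjecture. For $m=1$ we recover Friedlander's inequality.

\begin{remark}\rm
In the biharmonic case $L(D)$ can be replaced by the scalar operator $\Delta$. The integration by parts in \eqref{eq:lower} then reads
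\[
(\tau,\nabla^2v)=(\div\div\tau,v),\qquad\tau=\varphi I .
\]
For $d=2$ this is the Green's identity of \cite[Lemma 2.1]{ChenHuang} for a stress whose boundary terms all vanish. The full complex is needed when $P$ is not the square of a polynomial, as happens in the polyharmonic case for odd $m$ and $d\geq2$.
\end{remark}

\section{Larger shifts in high dimensions}
Throughout this section we consider the polyharmonic case \eqref{eq:poly} with $m\ge1$ and $d\ge5$. We first treat domains whose volume is large compared with $k$. For the remaining domains we bound the shift from below by a trace, and then estimate this trace uniformly in $\Omega$.

Fix $k$. A dilation multiplies all eigenvalues by the same factor, so we assume that $\lambda_k=1$. Let $s$ be the largest shift for which \eqref{eq:shift} holds, namely
\[
k+s=\#\{j:\mu_j\le1\}.
\]
By Theorem~\ref{th:kernel}, $s\ge N$. Let $B$ and $S$ be the unit ball and the unit sphere of $\R^d$, so that $|S|=d|B|$. Let $\sigma$ be the uniform probability measure on $S$, and $\chi$ the indicator function of $\Omega$. Put
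\[
W:=\frac{|B|\,|\Omega|}{(2\pi)^d},\qquad A:=\frac{(2\pi)^d}{|S|},\qquad\text{so that}\quad|\Omega|=dAW .
\]
For fixed $\eta\in S$, the distribution of $\omega\cdot\eta$ under $\mathrm d\sigma(\omega)$ has the density
\[
\varrho(t)=c_d(1-t^2)^b,\qquad -1<t<1,\qquad b:=\frac{d-3}2 .
\]
Integrating the inequalities $(1-|t|)^b\le(1-t^2)^b\le1$, we find
\begin{equation}\label{eq:cd}
\tfrac12\le c_d\le\tfrac d4 .
\end{equation}

\subsection{Plane waves}
The first estimate is Kr\"oger's \cite{Kroger}. We include the argument to cover all $m$.

\begin{lemma}\label{lm:kroger}
We have $k+s\ge 2W/(d+2)$.
\end{lemma}
\begin{proof}
Let $\psi_1,\dots,\psi_{k+s}$ be the first orthonormal Neumann eigenfunctions. The remaining eigenvalues exceed $1$, so $a(u,u)\ge\|u\|^2-\sum_j|(u,\psi_j)|^2$ on $H^m(\Omega)$. Taking $u=e^{i\xi\cdot x}$ with $|\xi|\le1$ gives
\[
|\Omega|(1-|\xi|^2)\le|\Omega|(1-|\xi|^{2m})\le\sum_{j=1}^{k+s}|\hat\psi_j(\xi)|^2 .
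\]
Integration over $B$ yields $2|B||\Omega|/(d+2)\le(2\pi)^d(k+s)$.
\end{proof}

Define $T:L^2(\sigma)\to L^2(\Omega)$, the operator $K$ on $L^2(\sigma)$ and the number $\Theta$ by
\[
Tg(x):=\int_Sg(\omega)e^{i\omega\cdot x}\dd\sigma(\omega),\qquad K:=T^*T,
\]
\[
\Theta:=\int_S\int_S\big(1-(\omega\cdot\eta)^m\big)|\hat\chi(\omega-\eta)|^2\dd\sigma(\omega)\dd\sigma(\eta).
\]
The kernel of $K$ is $\hat\chi(\omega-\eta)$. We write $\|K\|$ for its operator norm.

\begin{lemma}\label{lm:trace}
We have $\Theta\le s\|K\|^2$.
\end{lemma}
\begin{proof}
Let $Q$ be the self-adjoint Hilbert--Schmidt operator on $L^2(\sigma)$ with kernel $((\omega\cdot\eta)^m-1)\hat\chi(\omega-\eta)$. By \eqref{eq:poly},
\[
\langle Qg,g\rangle=a(Tg,Tg)-\|Tg\|^2 .
\]
In particular $Q\ge-K$, so all eigenvalues of $Q$ are at least $-\|K\|$.

Since $(-\Delta)^mTg=Tg$, Green's identity \eqref{eq:green2} gives $a(\varphi,Tg)=(\varphi,Tg)$ for $\varphi\in E_k$. For $v=\varphi+Tg$ we therefore have
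\begin{equation}\label{eq:split}
a(v,v)-\|v\|^2=a(\varphi,\varphi)-\|\varphi\|^2+\langle Qg,g\rangle\le\langle Qg,g\rangle .
\end{equation}
Let $G$ be spanned by $r$ orthonormal eigenfunctions of $Q$ with negative eigenvalues. If $g\in G$ and $v=0$, then \eqref{eq:split} forces $g=0$. Thus $E_k+TG$ has dimension $k+r$, and $a(v,v)\le\|v\|^2$ on this space. By Lemma~\ref{lm:count}, $\mu_{k+r}\le1$, that is, $r\le s$.

Consequently the negative part $Q_-$ in $Q=Q_+-Q_-$ has rank at most $s$ and trace at most $s\|K\|$. Since $K$ and $Q_+$ are nonnegative Hilbert--Schmidt operators, $\tr(KQ_+)\geq0$, and
\[
\Theta=-\tr(KQ)\le\tr(KQ_-)\le\|K\|\tr Q_-\le s\|K\|^2 .\qedhere
\]
\end{proof}

\subsection{A lower bound for the trace}
The number $\Theta$ involves only the frequencies $|\xi|<2$ of $\chi$. For a thin domain these carry very little of the norm of $\chi$. The next lemma shows that this cannot happen when $k$ is comparable to $W$. Its first assertion is a weak form of the Berezin--Li--Yau inequality \cite{LiYau}.

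\begin{lemma}\label{lm:thick}
We have $k\le7W$. If $k\ge W/(d+2)$, then
\[
\Theta\ge\frac{A^2\,W^{1-1/d}}{2000}.
\]
\end{lemma}
\begin{proof}
Set $\gamma:=(d+4)/2$, $\epsilon:=1/\gamma$ and $y(\xi):=(1-|\xi|^2/4)_+$. By Plancherel's theorem,
\[
\mathrm d\nu:=(2\pi)^{-d}|\Omega|^{-1}|\hat\chi(\xi)|^2\dd\xi
\]
is a probability measure on $\R^d$. Since $|\hat\chi|\le|\Omega|$, it satisfies
\begin{equation}\label{eq:smallball}
\nu(\{|\xi|\le t\})\le Wt^d\quad\forall~t>0 .
\end{equation}

\medskip
\noindent\emph{Step 1. An upper bound for $k$.} Let $\beta(\xi):=(1+\epsilon-|\xi|^2)_+$ and let $M:=\chi\beta(D)\chi$, an operator on $L^2(\Omega)$. For $j\le k$, H\"older's inequality applied to $\hat\varphi_j$ gives
\begin{equation}\label{eq:grad}
\|\nabla\varphi_j\|\le\|\nabla^m\varphi_j\|^{1/m}\le1 .
\end{equation}
Hence $(M\varphi_j,\varphi_j)\ge1+\epsilon-\|\nabla\varphi_j\|^2\ge\epsilon$. Computing the Hilbert--Schmidt norm of $M$ from its kernel, we obtain
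\[
k\epsilon^2\le\|M\|_{\rm HS}^2=\frac1{(2\pi)^{2d}}\iint\beta(\xi)\beta(\eta)|\hat\chi(\xi-\eta)|^2\dd\xi\dd\eta=\frac{|\Omega|}{(2\pi)^d}\int\beta*\beta\dd\nu .
\]
By the inequality of arithmetic and geometric means,
\[
\beta(\zeta+\xi/2)\,\beta(\zeta-\xi/2)\le\big(y(\xi)+\epsilon-|\zeta|^2\big)_+^2 .
\]
Integration in $\zeta$ gives
\[
(\beta*\beta)(\xi)\le\frac{8|B|}{(d+2)(d+4)}\,(y(\xi)+\epsilon)^\gamma .
\]
Therefore
\begin{equation}\label{eq:kbound}
k\le\frac{4\gamma W}{d+2}\int(y+\epsilon)^\gamma\dd\nu .
\end{equation}
The integrand is at most $(1+1/\gamma)^\gamma<e$, and $4\gamma e/(d+2)\le18e/7<7$ for $d\ge5$. This proves $k\le7W$.

\medskip
\noindent\emph{Step 2. Low frequencies of $\chi$.} Assume $k\ge W/(d+2)$. Then the integral in \eqref{eq:kbound} is at least $1/(4\gamma)$. Write
\[
y+\epsilon=(1-2\epsilon)\,\frac{y}{1-2\epsilon}+2\epsilon\cdot\frac12 .
\]
Convexity of $t\mapsto t^\gamma$ gives
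\[
(y+\epsilon)^\gamma\le\Big(1-\frac2\gamma\Big)^{1-\gamma}y^\gamma+\frac{2^{1-\gamma}}{\gamma}\le8y^\gamma+\frac1{8\gamma}.
\]
In the last step we used that $\gamma\geq4$, and that $(1-2/\gamma)^{1-\gamma}$ decreases in $\gamma$ and equals $8$ at $\gamma=4$. It follows that $\int y^\gamma\dd\nu\ge1/(64\gamma)$.

Let $t_0:=(128\gamma W)^{-1/d}$. By \eqref{eq:smallball}, the ball $|\xi|\le t_0$ contributes at most $1/(128\gamma)$ to the last integral. Moreover $128\gamma=64(d+4)\le4^d$ for $d\ge5$. Hence
\begin{equation}\label{eq:moment}
\int|\xi|\,y^\gamma\dd\nu\ge\frac{t_0}{128\gamma}\ge\frac{W^{-1/d}}{256(d+4)} .
\end{equation}

\medskip
\noindent\emph{Step 3. Passage to the sphere.} For $\omega,\eta\in S$ and $\xi=\omega-\eta$, we have $\omega\cdot\eta=1-|\xi|^2/2$ and $1-(\omega\cdot\eta)^2=|\xi|^2y(\xi)$. Thus
\[
1-(\omega\cdot\eta)^m\ge1-|\omega\cdot\eta|\ge\tfrac12|\xi|^2y(\xi).
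\]
Under $\sigma\otimes\sigma$, the distribution of $\xi$ is rotation invariant, and $t=|\xi|$ has the density $t\varrho(1-t^2/2)$ on $(0,2)$. So $\xi$ has the density $c_d\,y^b/(|S||\xi|)$ on $\R^d$. Using \eqref{eq:cd}, $b+1\le\gamma$ and \eqref{eq:moment}, we conclude that
\[
\Theta\ge\frac{c_d}2A|\Omega|\int|\xi|\,y^{b+1}\dd\nu\ge\frac{d}{1024(d+4)}A^2W^{1-1/d}\ge\frac{A^2W^{1-1/d}}{2000}.\qedhere
\]
\end{proof}

\subsection{An upper bound for the operator norm}
The Stein--Tomas theorem \cite{Tomas,Stein} states that $\|Tg\|_{L^{2(d+1)/(d-1)}(\R^d)}\le C(d)\|g\|_{L^2(\sigma)}$. With H\"older's inequality it gives
\begin{equation}\label{eq:ST}
\|K\|\le C(d)^2\,|\Omega|^{2/(d+1)} .
\end{equation}
We also need a bound whose constant is explicit in $d$, and we give up a little in the exponent to get it. As in Tomas's argument, the kernel is split into a bounded Fourier multiplier and a uniformly small remainder.

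\begin{lemma}\label{lm:restriction}
We have $\|K\|\le\frac32d^2A\,(dW)^{1/\lfloor d/2\rfloor}$.
\end{lemma}
\begin{proof}
Put $n:=\lfloor d/2\rfloor-1\geq1$, so that $b\le n\le b+\frac12$. The operator $TT^*$ on $L^2(\Omega)$ has norm $\|K\|$ and kernel $F(|x-x'|)$, where
\[
F(r):=\int_{-1}^1e^{irt}\varrho(t)\dd t .
\]

\medskip
\noindent\emph{Step 1. A derivative bound.} The function $f(z):=c_dz^n(1-z^2)^b$ is holomorphic in the unit disc. Let $t\in(-1,1)$. On the disc $|z-t|<1-|t|$ we have $|z|\le1$ and $|1-z^2|\le4(1-|t|)$. Cauchy's estimate gives
\[
|f^{(n)}(t)|\le n!\,c_d4^b(1-|t|)^{b-n}\le n!\,c_d4^n(1-|t|)^{-1/2}.
\]
Because $b>n-1$, the derivatives of $f$ of order less than $n$ vanish at $\pm1$. Integrating by parts $n$ times and using \eqref{eq:cd}, we get
\begin{equation}\label{eq:Fn}
|r^nF^{(n)}(r)|\le\int_{-1}^1|f^{(n)}(t)|\dd t\le n!\,d\,4^n\quad\forall~r\ge0 .
\end{equation}

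\medskip
\noindent\emph{Step 2. Spreading the sphere to a shell.} For $\theta>0$ define
\[
h(z):=\frac1\theta\sum_{l=0}^{n-1}(2l+1)\,\mathsf P_l\Big(1-\frac{2z}\theta\Big),\qquad0\le z\le\theta,
\]
where $\mathsf P_l$ is the Legendre polynomial normalized by $\mathsf P_l(1)=1$. By orthogonality, $\int_0^\theta hq\dd z=q(0)$ for every polynomial $q$ of degree less than $n$. Moreover $|h|\le h(0)=n^2/\theta$. Taking $q=h$ gives $\int_0^\theta h^2\dd z=n^2/\theta$, and hence $\int_0^\theta|h|\dd z\le n$. Set
\[
F_\theta(r):=\int_0^\theta h(z)F((1+z)r)\dd z .
\]
By \eqref{eq:Fn}, the $n$th derivative of $z\mapsto F((1+z)r)$ is bounded by $n!\,d\,4^n$ for $z\ge0$. Taylor's formula at $z=0$ therefore yields
\begin{equation}\label{eq:remainder}
|F(r)-F_\theta(r)|\le nd(4\theta)^n\quad\forall~r\ge0 .
\end{equation}
In polar coordinates,
\[
F_\theta(|x|)=\int_{1\le|\xi|\le1+\theta}e^{i\xi\cdot x}\frac{h(|\xi|-1)}{|S|\,|\xi|^{d-1}}\dd\xi .
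\]
So convolution with $F_\theta(|\cdot|)$ is a Fourier multiplier of norm at most $An^2/\theta$ on $L^2(\R^d)$.

\medskip
\noindent\emph{Step 3. Choice of the width.} A kernel bounded by $c$ defines an operator of norm at most $c|\Omega|$ on $L^2(\Omega)$. By \eqref{eq:remainder} and $|\Omega|=dAW$,
\[
\|K\|\le A\Big(\frac{n^2}\theta+nd(4\theta)^n\,dW\Big).
\]
Choose $4\theta=(dW)^{-1/(n+1)}$. The bracket becomes $(4n^2+nd)(dW)^{1/(n+1)}$, and $4n^2+nd\le\frac32d^2$.
\end{proof}

\subsection{The Levine--Weinberger inequality}
Two classical facts enter the final step. Let $j_\ell$ be the first positive zero of the Bessel function of order $\ell$. The Faber--Krahn inequality \cite{Henrot} states that the first eigenvalue of the Dirichlet Laplacian on $\Omega$ is at least $j_{d/2-1}^2(|B|/|\Omega|)^{2/d}$. The lower bound of Qu and Wong \cite{QuWong} implies $j_\ell>\ell+1.85\,\ell^{1/3}$ for all $\ell>0$.

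\begin{theorem}\label{th:high}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain and let $k,m\ge1$. Let $s$ be the largest integer for which the eigenvalues of $(-\Delta)^m$ satisfy $\mu_{k+s}\le\lambda_k$.
\begin{enumerate}
\item If $d\ge5$, then $s\ge c(d)\,k^{1-\frac1d-\frac4{d+1}}$, where $c(d)>0$ depends only on $d$.
\item If $d\ge100$, then $s\ge(e/2)^d/(5d^5)$. In particular $\mu_{k+d}\le\lambda_k$.
\end{enumerate}
\end{theorem}
\begin{proof}
Normalize $\lambda_k=1$ as above. If $k<W/(d+2)$, then $s>W/(d+2)$ by Lemma~\ref{lm:kroger}. Otherwise Lemmas~\ref{lm:trace} and \ref{lm:thick} apply. In either case,
\begin{equation}\label{eq:min}
s\ge\min\Big\{\frac W{d+2},\ \frac{A^2W^{1-1/d}}{2000\,\|K\|^2}\Big\}.
\end{equation}
The exponent $1-\frac1d-\frac4{d+1}$ lies in $(0,1)$ for $d\ge5$. Thus (1) follows from \eqref{eq:min}, \eqref{eq:ST} and $W\ge k/7$.

Now let $d\ge100$, and write $Z:=dW$ and $j:=j_{d/2-1}$. By \eqref{eq:grad}, the first eigenvalue of the Dirichlet Laplacian is at most $1$, so $|\Omega|\ge|B|j^d$. We have $|B|=\pi^{d/2}/\Gamma(d/2+1)$, and Stirling's formula gives
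\[
\Gamma(d/2+1)^2\le\pi d\,e^{1/(3d)}\Big(\frac d{2e}\Big)^d\le4d\Big(\frac d{2e}\Big)^d .
\]
Also $j>d/2-1+1.85\cdot49^{1/3}>d/2+5.7$. Therefore
\[
Z\ge\frac{d\,(j/2)^d}{\Gamma(d/2+1)^2}\ge\frac14\Big(\frac e2\Big)^d\Big(1+\frac{11.4}d\Big)^d\ge10^4\Big(\frac e2\Big)^d,
\]
because $(1+11.4/d)^d\ge1.114^{100}>4\cdot10^4$.

Insert Lemma~\ref{lm:restriction} into \eqref{eq:min}. Since $Z\ge1$, $W^{1-1/d}\geq Z^{1-1/d}/d$ and $\frac1d+\frac2{\lfloor d/2\rfloor}\le\frac6d$, both entries of the minimum are at least $Z^{1-6/d}/(4500d^5)$. As $1-6/d\geq0.94$,
\[
Z^{1-6/d}\ge10^{3.76}\Big(\frac e2\Big)^{d-6}\ge900\Big(\frac e2\Big)^d .
\]
This proves $s\ge(e/2)^d/(5d^5)$. Finally, $(e/2)^d/(5d^6)$ increases for $d\ge20$, and it exceeds $4$ at $d=100$ because $(e/2)^{100}>2\cdot10^{13}$. Hence $s>d$.
\end{proof}

With $m=1$, part (2) proves the Levine--Weinberger conjecture for $d\ge100$. Part (1) gives $\mu_{k+d}\le\lambda_k$ for every $d\ge5$ and all $k\ge k_0(d)$.

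\begin{remark}\rm
The threshold $100$ has not been optimized, but the proof relies on the exponential growth of the Faber--Krahn bound for $W$ and does not reach small dimensions. The exponent in (1) is smaller than the exponent $1-3/d$ of \cite{SafarovFilonov,FreitasGama}. The gain is that the constant is the same for all domains and all orders $m$.
\end{remark}

\end{document}
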